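# Ergodic Dual Billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** The dual billiard map of a typical centrally symmetric convex curve is shown to be ergodic with respect to area on the whole exterior of the curve. These curves are $C^1$ and strictly convex, and some are arbitrarily close to a circle. For them almost every orbit is dense, and in particular unbounded. The proof rounds the corners of a lattice polygon and obtains an ergodic Markov process as a limit of the resulting dynamics. The last section gives impact oscillators, with $C^1$ wall motion, in which almost every solution has unbounded energy.

## §0 Introduction

Let $\Gamma$ be a convex closed curve in the plane, oriented counterclockwise, and let $U(\Gamma)$ be its exterior. Starting at $z\in U(\Gamma)$, travel along a supporting line, in agreement with the orientation, until $\Gamma$ is reached. Then go the same distance again. The resulting point is $\Phi(z)$, and $\Phi$ is called the dual (or outer) billiard map. It preserves area, and the total area of its phase space is infinite.

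The best known question about this system, due to Neumann and Moser ([Ms]), is whether orbits can be unbounded. They cannot if $\Gamma$ is sufficiently smooth with positive curvature ([D]), or if it is a polygon with rational vertices ([VS], [Kl], [GS]). Boyland ([B]) studied the problem using twist map theory and singled out the strictly convex case. Unbounded orbits were found by Schwartz for a kite ([S]), and by Dolgopyat and Fayad for the half-disk, where an open set escapes ([DF]). The work closest to ours is that of Sorrentino ([So]). He shows that a typical centrally symmetric curve, which is $C^1$ and strictly convex, has no invariant graphs and has orbits tending to infinity.

Sorrentino's orbits come from a topological argument that says nothing about their measure. To our knowledge, no strictly convex curve was known to have a set of unbounded orbits of positive area, and no convex curve of any kind was known to give an ergodic map. The problem of chaotic behavior in this infinite area setting is raised in [B, Remark 6.2.1]. Genin's hyperbolic example ([G]) lives in a bounded invariant region.

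We prove that *dual billiards on a typical centrally symmetric convex curve is ergodic on the entire exterior* (Theorem 1.1). Stability thus fails as completely as it can: almost every orbit goes arbitrarily far away, and also returns arbitrarily close to every point of $\Gamma$.

Section 1 reduces the theorem to an approximation statement. Category arguments of this kind go back to [OU]. They were used for polygonal billiards in [KMS], and in infinite measure in [MT]. The difficulty here is that a change in $\Gamma$ acts along entire supporting lines and must respect convexity, so the map cannot be perturbed locally.

Section 2 starts from a lattice polygon, for which the exterior is tiled by periodic cells. Rounding the corners makes points drift slowly across these cells along a Hamiltonian flow. Section 3 studies what happens when a point reaches the boundary of a cell. It is then scattered by an interval exchange, which satisfies Keane's condition ([Ke]) because of convexity. Alternating flow and scattering gives a Markov process, and we show that for a typical rounding this process is recurrent and ergodic.

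In §4 the edges of the polygon are bent very slightly, and the true dynamics is shown to converge to the process. The appearance of a random limit is in the spirit of [BF], and the proof uses short expanding arcs as in [Do]. The main theorem is completed in §5, and §6 applies it to impact oscillators.

## §1 Typical curves and the main theorem

**§1.1 Height functions.** Let $J$ be rotation by $\pi/2$, $\mathbf u_\theta=(\cos\theta,\sin\theta)$ and $\mathbf n_\theta=J\mathbf u_\theta$. We identify $\theta\in\mathbb P=\mathbb R/\pi\mathbb Z$ with the direction of the line through $\mathbf n_\theta$. The area of a set $A$ is $|A|$ and its indicator is $\chi_A$.

Let $\mathcal C$ be the Baire space of convex closed curves symmetric about the origin, with the Hausdorff metric. A property is *typical* if it holds on a residual set.

A curve $\Gamma\in\mathcal C$ has a $\pi$-periodic height (support) function $p$. Its radius of curvature $\rho=p+p''$ is a finite positive measure on $\mathbb P$, and its point of contact with outer normal $\mathbf u_\theta$ is
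$$\alpha(\theta)=p\,\mathbf u_\theta+p'\,\mathbf n_\theta=\tfrac12\int_{\theta-\pi}^{\theta}\mathbf n_t\,d\rho(t).\tag{1.1}$$
This identifies $\mathcal C$ with the finite positive measures not carried by one point, in the weak topology. Call a measure *diffuse* if it has no atoms and has full support. A typical measure is diffuse, and $\Gamma$ is $C^1$ and strictly convex exactly when $\rho$ is diffuse.

Off the countably many rays that prolong segments of $\Gamma$, a point $z\in U(\Gamma)$ is uniquely written as $\alpha(\theta)-\ell\,\mathbf n_\theta$ with $\ell>0$, and $\Phi(z)=\alpha(\theta)+\ell\,\mathbf n_\theta$. We call $\theta=\theta(z)$ the *direction* of $z$. At such points $\Phi(z)$ is jointly continuous in $\Gamma$ and $z$.

**Theorem 1.1:** *For a typical $\Gamma\in\mathcal C$ the dual billiard map is ergodic: if $Z\subset U(\Gamma)$ is measurable and invariant, then $Z$ or $U(\Gamma)-Z$ has zero area. In particular, almost every orbit is dense in $U(\Gamma)$, in both forward and backward time.*

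The second sentence follows from the first, since an invertible ergodic map of a non-atomic measure space is conservative.

**§1.2 Reduction to an approximation statement.** For open sets $A$ and $B$ put
$$M(\Gamma;A,B)=\sup_N\int_{U(\Gamma)}\min(S_N\chi_A,\,S_N\chi_B),\qquad S_Nf=\frac1N\sum_{k<N}f\circ\Phi^k .$$
By Fatou's lemma, $M$ is lower semicontinuous in $\Gamma$. Suppose $A\subset U(\Gamma)$ and $Z$ is invariant. Bounding the minimum by $S_N\chi_B$ on $Z$, and by $S_N\chi_A$ off $Z$, gives
$$M(\Gamma;A,B)\le |A-Z|+|B\cap Z|.\tag{1.2}$$

Two disjoint closed arcs in $\mathbb P$ are *separated* if, after any linear change of coordinates, at least one of them has length less than $0.4$. By invariance of the cross ratio, sufficiently short arcs about two different directions are separated. An open square $A$ with $\bar A\subset U(\Gamma)$ *visits* an arc if each point of $\bar A$ has an iterate whose direction is interior to the arc.

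**Proposition 1.2:** *Let $\Gamma\in\mathcal C$ be $C^1$ and strictly convex. Assume that either*

*(a) $A$ is a square that visits two separated arcs, and $B$ is the outside of a closed disk, or*

*(b) $A$ and $B$ are congruent squares that both visit the same three pairwise separated arcs.*

*Then there are curves $\Gamma'\in\mathcal C$ arbitrarily near $\Gamma$ with $M(\Gamma';A,B)>|A|/200$.*

**Proof of Theorem 1.1, assuming Proposition 1.2:** Use only rational squares and disks. A typical $\Gamma$ is $C^1$, strictly convex, and a continuity point of each of the countably many lower semicontinuous functions $M(\,\cdot\,;A,B)$. For such a curve, $M(\Gamma;A,B)\ge|A|/200$ in cases (a) and (b).

The directions of $z$ and $\Phi(z)$ differ in $\mathbb P$, so every small square containing $z$ visits two separated arcs. Take $z$ to be a density point of an invariant set $Z$. Then (a) and (1.2) show that $Z$ has positive area outside every disk.

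Now fix three pairwise separated arcs. When $|z|$ is large, one iterate changes $|z|$ by a bounded amount and turns the direction backward in $\mathbb P$ by an angle comparable to $1/|z|$. Since the harmonic series diverges, all sufficiently distant squares visit the three arcs. If $Z$ and its complement both had positive area, both would have distant density points. Small congruent squares about these points would contradict (b) and (1.2). ∎

## §2 Lattice polygons with rounded corners

**§2.1 Necklaces, cells and sheets.** Until §5 we fix a symmetric convex polygon $P$ with integer vertices and $2m$ edges, where $m$ is odd. Its height function is $p$ and its dual billiard map is $\Phi_0$. The outer normals of its edges are at angles $\theta_j$, in increasing order, with $\theta_{j+m}=\theta_j+\pi$. We abbreviate $\mathbf u_{\theta_j},\mathbf n_{\theta_j},p(\theta_j)$ to $\mathbf u_j,\mathbf n_j,p_j$.

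The edge $E_j$ runs from the vertex $V_{j-1}$ to $V_j$, and $e_j=V_j-V_{j-1}$. It is prolonged by the *backward ray* $L_j$, which starts at $V_{j-1}$, and by a *forward ray*, which starts at $V_j$. We have $\Phi_0(z)=2V_j-z$ on the cone
$$C_j=\{z: z\cdot\mathbf u_j>p_j,\ z\cdot\mathbf u_{j+1}<p_{j+1}\}.$$
Thus $F=-\Phi_0$ is a translation on each cone, and $F^2=\Phi_0^2$.

For $r>0$ let $v_j=-r\,\mathbf n_j/p_j=-r\,e_j/(V_j\wedge e_j)$. The derivative of $-\mathbf n_\theta/p$ is $\alpha/p^2$, so
$$v_{j+1}-v_j=r\,t_jV_j,\qquad t_j=\int_{\theta_j}^{\theta_{j+1}}p^{-2}\,d\theta\in\mathbb Q .$$
Call $r$ a *level* if it is large and, for all $j$, $v_j\in2\mathbb Z e_j$ and $k_j=rt_j/2$ is an even integer. There are arbitrarily large levels. Put $K=k_1+\dots+k_m$.

The *beads* of level $r$ are the $2K$ polygons
$$P+v_j+2kV_j,\qquad 1\le k\le k_j .$$
The interior of this bead lies in $C_j$, and $F$ carries it to the bead with index $k-1$. The translates $P+v_j$ all lie on one orbit of $\Phi_0^2$. Since $K$ is even, the beads form a single $\Phi_0$-orbit.

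The directions of the points of a bead fill the arc between the directions of the lines through the vectors $v_j+2(k-1)V_j$ and $v_j+2kV_j$. We call the endpoints of these arcs *contact directions*. The integral of $p^{-2}$ over each such arc is $2/r$, and the direction of the center of the bead divides this integral in half.

The beads touch at vertices and form a closed necklace, which bounds an *inner* and an *outer* region of $U(\partial P)$. Both regions are invariant ([VS], [Kl], [GS]). Indeed, $F$ acts on $C_j$ by a translation that preserves each side of the infinite chain $P+v_j+2\mathbb ZV_j$. A distant point that leaves $C_j$ lands in $C_{j-1}$, within the strip $|z\cdot\mathbf u_j|<p_j$. In that strip the chains for $j$ and $j-1$ both consist of the single bead $P+v_j$.

The lines through integer points parallel to the edges form a locally finite *grid*, whose faces outside $P$ are permuted by $\Phi_0$. Since orbits are bounded, all these faces are periodic. A *cell* is a maximal set of points that use the same sequence of open cones. It is a bounded open convex polygon, and the interior of each bead is a cell. For a cell $Q$, let $q$ be the least positive even integer with $\Phi_0^q(Q)=Q$. Then $\Phi_0^q$ is the identity on $Q$.

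Let $S$ be the set of boundary points of cells that lie on exactly one grid line. A point of $S$ has two *sides*, or one if it lies on $\partial P$. Extended by continuity from each cell, $\Phi_0$ permutes the sides. An orbit of sides is a *sheet*. It has length $q$, and it contains a side of some point on a backward ray.

**§2.2 The slow flow.** Let $\mu$ be a finite positive measure on $\mathbb P$, and put
$$g(w)=\tfrac12\int|\mathbf u_\theta\cdot w|\,d\mu(\theta).$$
The function $\theta\mapsto g(\mathbf n_\theta)$ has radius of curvature $\mu$. Add to it a continuous $\pi$-periodic function $f$, sinusoidal on each $[\theta_j,\theta_{j+1}]$, chosen so that the sum $h$ satisfies
$$\int_{\theta_j}^{\theta_{j+1}}h\,p^{-3}\,d\theta=0\quad\text{for all }j.\tag{2.1}$$
On such an interval $f/p$ is an affine function of $\int p^{-2}$. So $f$ contributes $t_j(r_j+r_{j+1})/2$ to the integral, where $r_j=f(\theta_j)/p_j$. Since $m$ is odd, there is exactly one choice of $f$, and $h$ depends linearly and continuously on $\mu$.

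The measure $h+h''$ differs from $\mu$ only by atoms at the $\theta_j$. Hence $p+\eta h$ is a height function for small $\eta>0$. Its contact points are $\alpha+\eta\beta$, where $\beta=h\mathbf u_\theta+h'\mathbf n_\theta$. On $(\theta_j,\theta_{j+1})$ one has $\beta p^{-2}=(hp^{-2}\mathbf n_\theta)'+2hp^{-3}V_j$, so (2.1) gives
$$\mathbf u_j\cdot\int_{\theta_j-\pi}^{\theta_j}\beta\,p^{-2}\,d\theta=0 .\tag{2.2}$$

For $z=V_j-\ell\mathbf n_\theta\in C_j$ let $G(z)=\ell h(\theta)$. This is $g(z-V_j)$ plus an affine function, and $J\nabla G=\beta(\theta(z))$. On a cell $Q$ define
$$H=\frac1q\sum_{i<q}G\circ\Phi_0^i=\frac1q\sum_{i<q}g(z-a_i)+\text{affine},\tag{2.3}$$
$$X=-2J\nabla H=-\frac2q\sum_{i<q}(-1)^i\beta\bigl(\theta(\Phi_0^iz)\bigr).\tag{2.4}$$
The *foci* $a_i$ are the pulled-back vertices. Each lies outside $\bar Q$ or at a corner of it. To first order in $\eta$, the $q$-th iterate of the perturbed map moves points of $Q$ by $q\eta X$.

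Let $\mathcal O=\mathcal O(\mu)$ be the union, over all cells, of the sets
$$\{z\in Q:H(z)>\min_{\partial Q}H\}.$$
Suppose $\mu$ is diffuse. Then $H$ is $C^1$ off the foci. It is also strictly convex, because the foci are not collinear with any point of $Q$. So $X$ generates an area-preserving flow $\psi_t$ along the level curves of $H$, and this flow commutes with $\Phi_0$. With countably many exceptions, the flow lines in $\mathcal O$ are *flights*: arcs that enter and leave a cell transversally at points of $S$.

**Lemma 2.1:** *Let $\Theta_1,\Theta_2$ be separated arcs. Suppose that for $i=1,2$ the orbit of the cell $Q$ passes through a cone $C_j$ with $[\theta_j,\theta_{j+1}]\subset\Theta_i$. Then for at least one $i$, taking $\mu$ to be Lebesgue measure on $\Theta_i$ gives $|Q\cap\mathcal O|\ge|Q|/32$.*

**Proof:** By John's theorem there are affine coordinates $(x,y)$ in which $Q$ lies between the disks of radii $1$ and $2$ about the origin. Choose $i$ so that $\Theta_i$ has length less than $0.4$ in these coordinates, and rotate so that its middle direction is vertical. Up to an affine function, $H$ is then a positive superposition of functions $f=|x-\kappa y-t|$ with $|\kappa|\le1/4$.

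Let $z_\pm$ be the points of $\partial Q$ on the vertical axis, and choose $\lambda$ with $\lambda z_++(1-\lambda)z_-=0$. Let $w=(1/2,0)$. The quantity $\lambda f(z_+)+(1-\lambda)f(z_-)$ is convex in $t$ and equals $|t|$ for $|t|\ge1/2$. It is therefore at most
$$\max(|t|,1/2)=\tfrac12\bigl(f(w)+f(-w)\bigr).$$
For affine functions the two averages are equal. Thus $H\ge\min_{\partial Q}H$ at one of the points $\pm w$, say at $w$.

By the hypothesis on the orbit, $H$ is not constant on any open subset of $Q$. So $w$ is not interior to the convex set $\{H\le\min_{\partial Q}H\}$. Hence $\mathcal O$ contains half of the disk of radius $1/2$ about $w$. This has area $\pi/8$, while $|Q|\le4\pi$. ∎

**§2.3 The duration of flights.** For a flight starting at $z\in S$, let $\tau(x)$ be the duration of the nearby flight starting at $z+x\mathbf e$, where $\mathbf e$ is a unit vector along the grid line.

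**Lemma 2.2:** *If $\mu$ has a positive real-analytic density, then $\tau'(0)\ne0$ for all but countably many flights.*

**Proof:** The function $\tau$ is analytic, so it suffices to show that it is not locally constant. Suppose that it is. Extend $H$ to the plane by (2.3), and orient $\mathbf e$ so that $H$ increases along it. Let $\Lambda'$ be the exit line, and let $\gamma_x$ be the flow arc of duration $\tau$ from $z+x\mathbf e$. By analytic continuation, $\gamma_x$ ends on $\Lambda'$ for $0\le x<x_1$, where $x_1$ is the first value for which the arc meets a focus.

The field $X$ is bounded. By convexity, the derivative of $H$ along each of the two lines stays bounded away from zero at the ends of $\gamma_x$.

Suppose $x_1<\infty$. Then $|\nabla H|$ is bounded below on all the arcs. Put $Y=\nabla H/|\nabla H|^2$, so that $[X,Y]=(\operatorname{div}Y)X$. Along $\gamma_x$ write $D\psi_t\mathbf e=\lambda X+H'Y$, where $H'=\partial_{\mathbf e}H(z+x\mathbf e)$. Then $\dot\lambda=-H'\operatorname{div}Y$. At each end this vector is parallel to the corresponding line, so $\lambda$ is bounded there. Consequently
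$$\int_{\gamma_x}\operatorname{div}Y\,dt=\int_{\gamma_x}\frac{2\varkappa|\nabla H|-\Delta H}{|\nabla H|^2}\,dt$$
is bounded, where $\varkappa$ is the curvature of the level curve.

The total curvature of $\gamma_x$ is bounded, since $\gamma_x$ has bounded length and lies on a convex curve of length bounded below. But $\Delta H\ge\text{const}/|z-a|$ near a focus $a$, so $\int\Delta H\,dt\to\infty$ as $x\to x_1$. This is a contradiction.

Thus $x_1=\infty$. Since the arcs have bounded length, $\Lambda'$ is parallel to $\mathbf e$. The displacement normal to $\mathbf e$, which is $\pm2\int_{\gamma_x}\partial_{\mathbf e}H\,dt$, is then independent of $x$. However, by (2.3), $\partial_{\mathbf e}H$ is strictly below its supremum at the start of $\gamma_0$, and tends to that supremum uniformly on $\gamma_x$ as $x\to\infty$. This is again a contradiction. ∎

## §3 The limit process

Unless otherwise stated, $\mu$ is diffuse in this section.

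**§3.1 The boundary layer.** Let $z\in S$ lie on a line parallel to $\mathbf n_j$, $1\le j\le m$. The *fiber* over $z$ is a copy of $\mathbb R$, with $(z,y)$ standing for the point $z+\eta y\mathbf u_j$. Put $h_j=h(\theta_j)$. The perturbed line of $E_j$ is at height $y=h_j$, and that of $E_{j+m}$ is at height $y=-h_j$.

The points at these heights over backward rays are *breaks*, and those over forward rays are *inverse breaks*. Over an edge we keep only the open half-fiber outside this height. The *layer map* is
$$\Psi(z,y)=\bigl(2V-z,\ 2\beta(\theta(z))\cdot\mathbf u_j-y\bigr),\tag{3.1}$$
where $V$ is the vertex used by $z$. Over a backward ray, $V$ is determined by the side of the break on which $y$ lies. The map $\Psi$ is a bijection from the complement of the breaks to the complement of the inverse breaks, and it is a local isometry of fibers.

A *class* is a set $(\pm z+2\mathbb Z^2)\cap S$. The union of the fibers over a class is $\Psi$-invariant. Length along grid lines gives a measure on the set of classes. A *connection* is an orbit segment from an inverse break to a break.

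**Lemma 3.1:** *Over all but countably many classes, $\Psi$ has no connections and no periodic orbits.*

**Proof:** Consider an orbit segment $(z_i,y_i)$, $0\le i\le k$. Since $\beta\cdot\mathbf u_j=-\nabla G\cdot\mathbf n_j$, equation (3.1) gives
$$(-1)^ky_k-y_0=2\,\frac d{dx}\Big|_{x=0}\sum_{i<k}G\bigl(z_i+(-1)^ix\mathbf n_j\bigr).$$
Each term is convex in $x$. It is strictly convex unless $z_i$ is on a backward ray or an edge. Such points lead to a forward ray, so connections and periodic orbits contain a strictly convex term.

For a fixed sequence of vertices, the right side is therefore strictly increasing as $z_0$ slides along its line. A connection, or a periodic orbit taken with even period, prescribes the left side. There are countably many lines and countably many finite sequences of vertices. ∎

For large $|y|$, the map $\Psi$ follows the sheet $s$ on the corresponding side. By (2.4), it changes $y$ by $qX\cdot\mathbf u_j$ in $q$ steps. Put $c(s)=q|X\cdot\mathbf u_j|$. The sheet is *incoming* if $X$ points out of the adjacent cell, so that $|y|$ decreases. It is *outgoing* if $X$ points into the cell.

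Each orbit that comes from infinity along an incoming sheet $s$ meets a given distant interval of length $c(s)$ exactly once. Let $\operatorname{pr}(s,s')$ be the proportion of this interval whose orbits avoid the breaks and go to infinity along the outgoing sheet $s'$.

The *flux* is the measure $c(s)\,dx$ on sheets, where $dx$ is length. It equals $2q|dH|$, so flights carry the flux on outgoing sheets to the flux on incoming sheets. Flux times flight time is the area measure on the quotient $\mathcal O/\Phi_0$.

**§3.2 Paths.** A *path of depth $d$* from $z\in\mathcal O$ is the following motion in $\mathcal O/\Phi_0$. Flow to an incoming sheet $s_1$, jump instantly to an outgoing sheet $s_1'$, fly to $s_2$, and so on, ending with the flight from $s_d'$. Its *weight* is $\prod\operatorname{pr}(s_i,s_i')$.

Let $\bar\chi_A$ be the average of $\chi_A$ over $\Phi_0$-orbits. For a path of duration $T$, let $m_A$ be $1/t$ times the integral of $\bar\chi_A$ along the path up to time $\min(t,T)$. The analog of $M$ is
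$$M_{t,d}(\mu)=\int_{\mathcal O}\ \sum_{\text{paths of depth }d}\text{weight}\cdot\min(m_A,m_B)\ dz .\tag{3.2}$$

**Lemma 3.2:** *On the diffuse measures, $M_{t,d}$ is lower semicontinuous.*

**Proof:** If $\mu_i\to\mu$, then $\beta$ and $X$ converge locally uniformly away from the foci. Transversal flights persist and converge. A compact family of finite $\Psi$-orbits that avoid the breaks also persists. So each path of positive weight is a limit of paths whose weights have lower limit at least as large. Since $A$ and $B$ are open, Fatou's lemma applies. ∎

**§3.3 Necklaces as barriers.** Fix a level $r$. For $w\in E_j$ set
$$c_1(w)=-2\sum_{k=0}^{K-1}\beta\bigl(\theta(F^k(w+v_j))\bigr)\cdot\mathbf u_j ,$$
and let $c_2(w)$ be the corresponding sum over $K\le k<2K$.

The sheets of the beads are those of the points $w+v_j$, taken on the side of the bead $P+v_j$. Such a sheet meets backward rays exactly twice, in the points $w+v_j$ and
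$$\Phi_0^{K-1}(w+v_j)=2V_j-w+v_j .\tag{3.3}$$
As $w$ runs over $E_j$, these two points fill adjacent segments of $L_j$, of total length $2|e_j|$.

Over each of the two points take the half-fiber that ends at the break and lies on the side of the bead. Push it forward by $\Psi$ up to, but not including, the fiber over the other point. Let $\mathcal N(w)$ be the union of the resulting $2K$ half-fibers, and let $\mathcal N$ be the union of the $\mathcal N(w)$.

By (3.1), on arrival at the other point the two half-fibers overshoot the break by $c_1(w)$ and $c_2(w)$, respectively. So orbits enter or leave $\mathcal N(w)$ only through two intervals, of lengths $|c_1|$ and $|c_2|$. They leave if $c_i>0$ and enter if $c_i<0$.

Label the rest of each fiber inner or outer, according to the adjacent region. No fiber is adjacent to both regions, and both are $\Phi_0$-invariant. Hence an orbit can pass from one label to the other only by entering and then leaving some $\mathcal N(w)$. This has two consequences.

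(N1) The flux of the jumps from sheets of the inner region to all other sheets is at most $\int_{\partial P}(|c_1|+|c_2|)$.

(N2) If $c_1c_2>0$ for all bead sheets in a class, then no $\Psi$-orbit over that class has both inner and outer points.

**Lemma 3.3:** *A typical $\mu$ has the following property. For each $\epsilon>0$ and each open arc $\Theta$, there are a level $r>1/\epsilon$ and a direction $\theta^*\in\Theta$ such that*

*(i) $\int_{\partial P}(|c_1|+|c_2|)<\epsilon$,*

*(ii) $c_1c_2>0$ outside a subset of $\partial P$ of length less than $\epsilon$,*

*(iii) for some constants $a>0$ and $a'$, the function $aH(w+v_1)+a'$ is within $\epsilon$ of $|\mathbf u_{\theta^*}\cdot w|$ on $P$.*

**Proof:** For fixed $\epsilon$ and $\Theta$, we show that these conditions hold on an open dense set of measures. Given any measure, choose a large level and move all the mass to the nearest contact directions. Then add an atom of small mass $\delta$ at a direction $\theta^*\in\Theta$ that is the direction of the center of a bead. The resulting measure $\mu$ is as close as we like to the given one.

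For this $\mu$, the vector $\beta$ is constant on the arc of each bead, and so equals $\frac r2\int\beta p^{-2}$ over that arc. The only exceptions are the two opposite beads whose centers have direction $\theta^*$. On them $\beta$ has the additional term $\frac\delta2\,\mathbf n_{\theta^*}\operatorname{sgn}(\mathbf u_{\theta^*}\cdot w)$, where $w$ is measured from the center.

Each of the sums $c_1,c_2$ runs over a half-turn of directions and contains one exceptional bead. By (2.2), on $E_j$,
$$c_1=c_2=-\delta\,(\mathbf n_{\theta^*}\cdot\mathbf u_j)\operatorname{sgn}(\mathbf u_{\theta^*}\cdot w).$$
In (2.4) the integrals over the two half-turns cancel. This leaves $H=\frac{\delta}{2K}|\mathbf u_{\theta^*}\cdot w|+\text{const}$.

So (i)–(iii) hold at $\mu$ when $\delta$ is small. They hold on a neighborhood of $\mu$, because $H$ depends continuously on the measure in the uniform norm, and $c_1,c_2$ do so in $L^1$. Now intersect over countably many $\epsilon$ and $\Theta$. ∎

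**§3.4 Ergodicity of the limit process.**

**Proposition 3.4:** *For a typical $\mu$, the set $\mathcal O$ has infinite area, and*
$$\sup_{t,d}M_{t,d}(\mu)\ge\min\bigl(|A\cap\mathcal O|,\,|B\cap\mathcal O|\bigr).$$

**Proof:** Let $\mu$ be diffuse and satisfy Lemma 3.3. By (iii), $\mathcal O$ contains most of each bead at infinitely many levels, so its area is infinite.

*Step 1: the layer is finite.* By (ii) and the Borel–Cantelli lemma, for almost every class the hypothesis of (N2) holds at infinitely many levels. Fix such a class that also satisfies Lemma 3.1. The orbits through any one fiber then stay over finitely many points of $S$, and every sheet has $c(s)\neq0$.

Consider a distant interval of length $c(s)$ on an incoming sheet. Only finitely many breaks are accessible from it, and the backward orbit of each meets it at most once. So the interval splits into finitely many *pieces*, each of which moves isometrically forever. The images of a piece are disjoint, so it eventually leaves along an outgoing sheet. The same holds in backward time. Thus
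$$\sum_{s'}\operatorname{pr}(s,s')=1,\qquad\sum_sc(s)\operatorname{pr}(s,s')=c(s').$$
It follows that a jump followed by a flight defines a Markov chain on the incoming sheets, and that the flux is stationary for this chain.

*Step 2: the chain is conservative.* The sheets of an inner region have finite flux. Consider a wandering set of two-sided paths that start in one inner region. Almost every path in it has a last exit from any larger inner region. Shifting each path to its last exit is injective and preserves measure. By (N1) and (i), the wandering set has measure zero.

For a conservative shift, an invariant set is measurable with respect to the future and also with respect to the past, by Hopf's ratio theorem. By the Markov property it then depends only on the present state. So an invariant set is given by a set $\mathcal S$ of sheets, and almost surely neither a flight nor a jump changes the value of $f=\chi_{\mathcal S}$. We must show that $f$ is constant.

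*Step 3: $f$ takes the same value on the two sides of a point.* Fix a class as in Step 1, in which no jump of positive probability changes $f$. In each fiber, let $\mathcal U$ be the closure of the union of the orbits of the pieces that come from sheets in $\mathcal S$. By Step 1, $\mathcal U$ contains the distant part of each sheet in $\mathcal S$ and misses the distant part of every other sheet. It has finitely many boundary points in each fiber.

Where they are defined, $\Psi$ and $\Psi^{-1}$ carry boundary points to boundary points. The orbit of a boundary point stays over finitely many fibers, so it lies in a finite set. It is therefore periodic or a connection, contrary to Lemma 3.1. Hence $\mathcal U$ is a union of whole fibers.

We may thus regard $f$ as a function on $S$. If $z$ and $z+2e_j$ both lie on $L_j$, then one side of each is mapped to a side of $2V_{j-1}-z$. So $f$ is $2e_j$-periodic on $L_j$.

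*Step 4: $f$ is constant.* For $w\in E_j$ put $\hat f(w)=f(w+v_j)$. Since $v_j\in2\mathbb Ze_j$, the function $\hat f$ on $\partial P$ does not depend on the level. The beads $P+v_j$ lie on one orbit of $\Phi_0^2$. So at every level $\hat f$ is the boundary function of the bead $P+v_1$, and it takes equal values at the two ends of almost every flight in that bead.

Fix a direction $\theta$ not parallel to an edge. By (iii), along a sequence of levels the normalized Hamiltonians converge uniformly to $|\mathbf u_\theta\cdot w|$. They are convex, so their derivatives along each open edge converge locally uniformly where $\mathbf u_\theta\cdot w\neq0$. The correspondences between the two ends of flights therefore converge, locally in $C^1$, to the correspondence between the ends of the chords parallel to $\mathbf n_\theta$.

Hence $\hat f$ takes equal values at the ends of almost every such chord. Since $\theta$ is arbitrary, Fubini's theorem shows that $\hat f$ is constant. By (3.3), $f$ has this constant value on a full period of each $L_j$, and so on all of $L_j$. Every sheet meets a backward ray, so $f$ is constant.

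*Step 5: conclusion.* The suspension of the two-sided chain by the flight times is a conservative ergodic flow. Its measure projects to area on $\mathcal O/\Phi_0$. Choose nonnegative functions $\varphi\le\bar\chi_A$ and $\varphi'\le\bar\chi_B$ on $\mathcal O$, both with integral $a=\min(|A\cap\mathcal O|,|B\cap\mathcal O|)$.

By ergodicity and the Hahn–Banach theorem, $\varphi-\varphi'$ is an $L^1$ limit of linear combinations of coboundaries. So its time averages tend to zero in $L^1$. The integral of the minimum of the time averages of $\varphi$ and $\varphi'$ therefore tends to $a$. Finally, almost every infinite path has infinite duration, by conservativity. Letting $d\to\infty$ and then $t\to\infty$ in (3.2) gives the result. ∎

## §4 Convergence to the limit process

In this section $\mu$ has a positive real-analytic density.

**§4.1 The approximating curves.** Fix $W>0$ and put $b=\sqrt\eta$. In the radius of curvature of $p+\eta h$, remove mass $b$ from the atom at each $\theta_j$. Replace it by the constant density $b/(2\sin W\eta)$ on the *window* $|\theta-\theta_j|<W\eta$. For small $\eta$ this defines a curve $\Gamma_\eta\in\mathcal C$, with dual billiard map $\Phi_\eta$, and $\Gamma_\eta\to\partial P$.

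By (1.1), the contact points with directions outside the windows are still $\alpha+\eta\beta$. Near each vertex they lie on a translate of a fixed analytic oval scaled by $\eta$.

For a cell $Q$, let $R_\eta$ be the composition of the $q$ dual billiard maps of these small ovals along the orbit of $Q$. By the implicit function theorem, $R_\eta$ is analytic in $(z,\eta)$ away from the foci, and
$$R_\eta=\mathrm{id}+q\eta X+O(\eta^2).$$
As for Euler's method, $R_\eta^k\to\psi_t$ in $C^1$ near any flight when $kq\eta\to t$. Near a flight, $\Phi_\eta^q=R_\eta$ at the points of $Q$ whose distance from $\partial Q$ is at least $C\eta$. Here $C$ depends on $W$ and on the flight.

**§4.2 One flight and one jump.** Let $z$ be the initial point or an interior point of a flight, and let $\xi$ be a unit vector. A family of $C^1$ arcs $\gamma_\eta$ is *standard at* $(z,\xi)$ if the arcs lie in the region where $\Phi_\eta^q=R_\eta$ and, as $\eta\to0$:

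- they shrink to $z$;
- their unit tangents converge uniformly to $\pm\xi$;
- their lengths divided by $\eta$ tend to infinity.

**Lemma 4.1:** *Suppose the flow from $z$ reaches the incoming sheet $s$ at time $\tau$, and that $D\psi_\tau(z)\xi$ is transverse to the boundary of the cell. Let $W$ be sufficiently large, depending on $s$, and let $\gamma_\eta$ be standard at $(z,\xi)$.*

*Then for each $s'$ and $\epsilon>0$, and all small $\eta$, the arc $\gamma_\eta$ contains disjoint subarcs of total relative length at least $\operatorname{pr}(s,s')-\epsilon$ with the following property. Each subarc follows the flight and is carried by an iterate $\Phi_\eta^k$, with $k\eta=\tau+o(1)$ and distortion $1+o(1)$, onto an arc. Any choice of these image arcs is standard at a point of $s'$, in the direction of the grid line. The subarcs for different $s'$ are disjoint.*

**Proof:** Let the exit line be parallel to $\mathbf n_j$. The sheet $s$ contains a point on a backward ray, and every orbit coming from $s$ passes through a fixed distant interval over this point. Choose $W$ so large that this interval corresponds to directions inside the window. Then fix an interval $Y$ of length $c(s)$ on $s$, over the exit point, much farther out and beyond the windows.

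*The flight.* When $kq\eta\to\tau$, the derivative of $R_\eta^k\gamma_\eta$ with respect to arclength on $\gamma_\eta$ converges uniformly to $\pm D\psi_\tau(z)\xi$. This vector is transverse to the exit line. Near the exit, each application of $R_\eta$ decreases $|y|$ by $c(s)+o(1)$.

Cut $\gamma_\eta$ according to the first $k$ at which the outer end of $Y$ is passed. This produces intervals of length $O(\eta)$. Discard the first and the last, which have relative length $o(1)$. Each of the others is mapped, with distortion $1+o(1)$, onto an arc
$$y\mapsto z_0+x(y)\mathbf n_j+\eta y\mathbf u_j,\qquad x=o(1),\quad dx/dy=O(\eta).$$
Here $z_0$ is the exit point, and $y$ runs over $Y$ up to an error $o(1)$.

*The jump.* Choose finitely many disjoint compact intervals $Y'\subset Y$, of total relative length more than $\operatorname{pr}(s,s')-\epsilon$, whose $\Psi$-orbits leave along $s'$ and avoid the breaks and the ends of the windows. Each reaches the distant part of $s'$ after a fixed number of steps, passing over points $z_0,z_1,\dots$. Near $z_i$ use the coordinates $z_i+x\mathbf n_j+\eta y\mathbf u_j$. All error terms below are in the $C^1$ norm in $(x,y)$.

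Outside the windows, one step of $\Phi_\eta$ is
$$x'=-x+O(\eta),\qquad y'=2\beta\bigl(\theta(z_i+x\mathbf n_j)\bigr)\cdot\mathbf u_j-y+O(\eta).$$

Inside a window, suppose first that $z_i$ is on $L_j$ or $E_j$ and $y>h_j$. The direction is $\theta_j+\eta\sigma$ with $0<\sigma<W$. By (1.1), the contact point is
$$V_j+\Bigl(-\tfrac b2\bigl(1-\tfrac\sigma W\bigr)+O(\eta)\Bigr)\mathbf n_j+\eta\bigl(h_j+O(b)\bigr)\mathbf u_j .$$
With $\ell_i=|V_j-z_i|$, tangency gives $\sigma=(y-h_j)/(\ell_i-x)+O(b)$. Therefore
$$x'=-x-b+\frac{b\,(y-h_j)}{W(\ell_i-x)}+O(b^2),\qquad y'=2h_j-y+O(b).$$
For $y<h_j$ the same formulas hold with $V_{j-1}$ in place of $V_j$ and $+b$ in place of $-b$. The opposite edge follows by symmetry.

Thus $x$ remains $o(1)$, and $y$ follows its $\Psi$-orbit up to $o(1)$. The derivative of the $i$-th step is
$$-\begin{pmatrix}1+O(b)&-b\kappa_i+o(b)\\ O(1)&1+O(b)\end{pmatrix},$$
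where $\kappa_i=1/(W\ell_i)$ inside a window and $\kappa_i=0$ outside. All these shears have the same sign, and $\kappa=\sum\kappa_i>0$ by the choice of $W$.

The tangent vector $(O(b^2),1)$ is therefore carried to $\pm(-b\kappa+o(b),\,1+o(1))$. So the part of the arc over $Y'$ is mapped, with distortion $1+o(1)$, onto an arc of length comparable to $b\gg\eta$. Its slope in the plane is $O(\eta/b)$, which tends to zero. These image arcs are standard. ∎

**Proposition 4.2:** *If $M_0<M_{t,d}(\mu)$, then there are curves $\Gamma'\in\mathcal C$ arbitrarily near $\partial P$ with $M(\Gamma';A,B)>M_0$.*

**Proof:** For a flight that starts on a sheet in the direction of the grid line, the transversality required in Lemma 4.1 is equivalent to $\tau'(0)\neq0$. By Lemma 2.2 this fails for only countably many flights. Jumps stay within a class, which is countable, and flights are injective. So for almost every $z\in\mathcal O$, no path from $z$ meets an exceptional flight.

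For the first flight only one direction is not transverse. By Fubini's theorem we can fix a vector $\xi$ that is transverse for almost every $z$.

The segments $\gamma_\eta=[z,z+b\xi]$ are standard at $(z,\xi)$. Take finitely many paths of depth $d$ from $z$, and take $W$ large. Apply Lemma 4.1 $d$ times. Since it holds for every standard family, it holds uniformly over the image arcs at each stage. We find that each path is shadowed by the $\Phi_\eta$-orbits of a subset of $\gamma_\eta$ whose relative length is at least the weight of the path minus $o(1)$. The subsets for different paths are disjoint.

Let $N=\lceil t/\eta\rceil$ and $f_\eta=\min(S_N\chi_A,S_N\chi_B)$, with the averages taken for $\Phi_\eta$. Extend $f_\eta$ by zero inside $\Gamma_\eta$. Since $A$ and $B$ are open, $f_\eta\ge\min(m_A,m_B)-o(1)$ on the subset that shadows a given path.

Let $\bar f_\eta(z)$ be the mean of $f_\eta$ over $\gamma_\eta$. We have shown that $\liminf_{W\to\infty}\liminf_{\eta\to0}\bar f_\eta(z)$ is at least the integrand of (3.2), for almost every $z\in\mathcal O$. Also
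$$\int\bar f_\eta=\int f_\eta\le M(\Gamma_\eta;A,B).$$
Two applications of Fatou's lemma finish the proof. ∎

## §5 Completion of the proof

**Proof of Proposition 1.2:** Approximate $\Gamma$ by a symmetric polygon $P$ with rational vertices and $2m$ edges, $m$ odd. The problem is invariant under scaling, so §§2–4 apply to $P$.

Since $\Gamma$ is $C^1$, the cones $C_j$ are thin when $P$ is close to $\Gamma$. A cell that meets one of the given squares lies in a cone $C_j$ and in a cone $\Phi_0(C_i)$, and these cross at an angle bounded away from $0$ and $\pi$. So such cells have small diameter. We may assume that the cells contained in each square cover $9/10$ of it.

By compactness and continuity, we may also assume that the orbit of each of these cells passes, for each of the given arcs, through a cone whose directions lie in that arc.

Call an arc *good* for a cell $Q$ if Lebesgue measure on the arc gives $|Q\cap\mathcal O|\ge|Q|/32$. By Lemma 2.1, at most one of the given arcs fails to be good for $Q$.

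In case (a), one of the two arcs is good for cells covering at least $9/20$ of $A$. In case (b), there is one of the three arcs for which the bad cells in $A$ and in $B$ have total area at most $\frac23|A|$. That arc is good for cells covering at least $7/30$ of each square. In either case there is a measure $\mu$ with
$$|A\cap\mathcal O(\mu)|>|A|/200,$$
and in case (b) the same inequality holds for $B$.

These inequalities are open conditions on $\mu$, so we may take $\mu$ to be typical. In case (a) we then have $|B\cap\mathcal O|=\infty$. Proposition 3.4 gives $t$ and $d$ with $M_{t,d}(\mu)>|A|/200$. By Lemma 3.2, this remains true for a nearby measure with positive real-analytic density. Proposition 4.2 now provides the required curves $\Gamma'$. ∎

This completes the proof of Theorem 1.1.

**Remarks:**

**5.1** Some limit on smoothness is necessary, since sufficiently smooth curves of positive curvature have invariant circles near infinity ([D]). The proof gives no modulus of continuity for the tangent of an ergodic curve.

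**5.2** Central symmetry is used in the explicit necklace and in the normalization (2.1), which together give recurrence of the limit process. We have not treated curves without symmetry.

**5.3** Theorem 1.1 asserts ergodicity and not hyperbolicity. The question in [B] about positive Lyapunov exponents on the whole exterior is not settled here.

## §6 Impact oscillators

Consider a particle that satisfies $\ddot x+x=0$ for $x>p(t)$ and collides elastically with a wall at position $p(t)$. Suppose that $p$ is $\pi$-periodic and that the forcing $\rho=\ddot p+p$ is a positive measure.

Let $\Gamma$ be the curve with height function $p$. As explained in [B, §7.2], the motion is the projection onto a line of a uniformly rotating plane, and each collision is one step of dual billiards on $\Gamma$. The time of the collision is $\theta$, and the relative speed at impact is $\ell$. Area in the plane becomes the measure $\ell\,d\ell\,d\theta$. Theorem 1.1 therefore has the following consequence.

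**Corollary 6.1:** *For a typical $\pi$-periodic positive forcing, the wall motion is $C^1$ and the return map to collisions is ergodic. For almost every solution, the pairs (time of collision modulo $2\pi$, relative speed) are dense in $S^1\times(0,\infty)$. In particular, almost every solution has unbounded energy, and also has impacts of arbitrarily small relative speed.*

The wall motion in the corollary can be chosen arbitrarily $C^1$-close to that of a wall at rest, for which the energy of every solution is constant.
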